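\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\MB}{M_{\mathrm B}}
\newcommand{\MD}{M_{\mathrm{dR}}}
\newcommand{\RB}{R_{\mathrm B}}
\newcommand{\RD}{R_{\mathrm{dR}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Hypertranscendence of the Cauchy kernel]{The differential equations of
the Riemann--Hilbert correspondence on a compact Riemann surface and the
hypertranscendence of the matrix Cauchy kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{flat vector bundles, factor of automorphy, Cauchy kernel, monodromy,
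hypertranscendence, Strebel differential, twist flow}

\maketitle

ABSTRACT: We determine all algebraic differential equations satisfied by the
map which takes an $SL_r$-connection on a compact Riemann surface to its
monodromy. For every surface of genus at least two and every $r\ge2$, they are
exactly the equations satisfied by all symplectic maps. It follows that the
determinant of the Cauchy kernel of a flat vector bundle, viewed as a function
of the factor of automorphy, satisfies no algebraic partial differential
equation at all. In particular the theta function formula for the Cauchy kernel
of a line bundle has no analogue in higher rank, even if arbitrary holomorphic
functions of fewer variables are allowed. The main tool is a growth estimate
along a line of connections built from a Strebel differential. It shows that
Goldman's twist flows are symmetries of the equations in question, although the
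complex structure of the surface is held fixed.

\section{Introduction} \label{S:intro}

Let $X$ be a compact Riemann surface of genus $g$ and $\Delta$ a line bundle of
half-order differentials on $X$. We begin with the following problem. {\sl
Given a factor of automorphy $\chi\colon\pi_1(X)\to GL_r(\C)$ with
$h^0(\chi\otimes\Delta)=0$, express in terms of $\chi$ the Cauchy kernel
$K(\chi;p,q)$, that is, the multiplicative matrix half-order differential whose
only singularity is a simple pole at $p=q$ with residue $I_r$.} For $r=1$ the
answer is classical. If $\chi$ is unitary and corresponds to the point $z$ of
the Jacobian, then
\begin{equation} \label{scalar}
K(\chi;p,q)=\frac{\theta[z](\phi(q)-\phi(p))}{\theta[z](0)\,E(q,p)},
\end{equation}
where $\phi$ is the Abel--Jacobi map and $E$ is the prime form. Ball and
Vinnikov \cite{bv} showed that in any rank the Cauchy kernel solves the
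zero-pole interpolation problem, obeys a matrix Fay trisecant identity, and
yields the determinantal representations of plane models of $X$ (see also
\cite{fay}). They pointed out that no analogue of \eqref{scalar} was known when
$r\ge2$ and $g\ge2$.

The kernel depends algebraically on the holomorphic bundle. The difficulty
therefore lies in the passage between a factor of automorphy and a holomorphic
bundle with connection, that is, in the Riemann--Hilbert correspondence. The
transcendence of this correspondence has been approached in several ways since
the work of Simpson \cite{simpsontr}. In rank one it is an isomorphism of
commutative Lie groups, for which Pila and Tsimerman \cite{pt} have proved an
Ax--Schanuel theorem. In rank two, Dumas and Kent \cite{dk} proved that the
monodromy representations of the projective structures on any given $X$ are
Zariski dense in the character variety; this rules out algebraic relations but
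not differential ones. Differential relations have been studied when the
surface is allowed to vary, so that the mapping class group acts on them. This
is how Cantat and Loray \cite{cl} proved the irreducibility of the sixth
Painlev\'e equation. That symmetry is not available for an individual surface,
such as a curve defined over a number field.

Our aim here is to find all the differential relations, for each individual
surface and in each rank. The Riemann--Hilbert map preserves the natural
symplectic forms, and this amounts to a system of first order equations. We
prove that there are no others. {\sl For every $X$ of genus $g\ge2$ and every
$r\ge2$, an algebraic differential equation satisfied by the $SL_r$
Riemann--Hilbert map is satisfied by every local symplectic map between the two
moduli spaces} (Theorem \ref{T:main}). This may be viewed as a nonabelian
counterpart of the theorems of Mahler \cite{mahler} and Bertrand--Zudilin
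\cite{bz} on the differential equations of modular functions. Its conclusion,
however, resembles H\"older's theorem on the gamma function.

We deduce a negative solution of the problem above. {\sl The function
$\chi\mapsto\det K(\chi;p,q)$ and all of its partial derivatives are
algebraically independent. It cannot be obtained from theta functions and
holomorphic functions of fewer variables by finitely many substitutions,
differentiations, quadratures and inversions} (Theorem \ref{T:kernel} and
Corollary \ref{C:noformula}). The same holds for every nonconstant quotient of
nonabelian theta functions. We also obtain a differential form of the theorem of
Dumas and Kent.

The proof has an analytic and an algebraic part. Given a simple closed curve
$\gamma$, take a quadratic differential which presents $X$ as a single cylinder
with core $\gamma$. It determines a line of connections. In the real directions
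of this line the transport across the cylinder grows exponentially, while the
differential invariants of the twist along $\gamma$ grow subexponentially. A
nonzero entire function of exponential type cannot decay exponentially along
the real axis, so the transport is transcendental over the invariants. Hence
the twist preserves every differential equation of the Riemann--Hilbert map.
The algebraic part shows that twists generate all Hamiltonian vector fields to
any finite order.

Several ingredients are known. The twist flows are due to Goldman \cite{gold2}.
The link between Strebel differentials and Fenchel--Nielsen coordinates is
familiar in WKB analysis (see \cite{hn}). The rescaling of exponentials in
Section \ref{S:twist} rests on the Kolchin--Ostrowski argument \cite{kolchin}
and is analogous to Ramis's exponential torus. Lemma \ref{L:span} is a generic
version of the rigidity of simple lengths studied in \cite{wolpert} and
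\cite{bcl}, and the use of transvections in Section \ref{S:lie} is modelled on
the standard argument for Lefschetz pencils.

We mention what is not done here. We treat only compact surfaces and the groups
$SL_r$, and we do not prove an Ax--Schanuel theorem for arbitrary subvarieties.
Our results do not exclude representations of the Cauchy kernel by infinite
series, or formulas whose input is an algebraic description of the bundle.

The remaining sections are arranged as follows. Section \ref{S:mon} states the
main theorem and recalls the twist flows. Section \ref{S:growth} contains the
growth estimates, and Section \ref{S:twist} derives the invariance under
twisting. Section \ref{S:lie} studies the Lie algebra of the twist flows and
completes the proof. Section \ref{S:kernel} returns to the Cauchy kernel.

\section{The monodromy map and its differential equations} \label{S:mon}

Throughout, $g\ge2$ and $r\ge2$. We put $\pi=\pi_1(X)$ and $G=SL_r(\C)$, and
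$T\subset G$ is the diagonal torus. Paths are composed from right to left.

The variety $\Hom(\pi,G)$ is irreducible \cite{rbc}. Let $\RB$ be the open
subset of irreducible representations and $\MB$ its quotient by conjugation.
Both are smooth. The variety $\MB$ has dimension
\[
d=(2g-2)(r^2-1)
\]
and carries Goldman's algebraic symplectic form \cite{gold1}. It is open in the
affine variety whose coordinate ring consists of the {\it trace polynomials},
the polynomials in the functions $\rho\mapsto\tr\rho(\sigma)$, $\sigma\in\pi$.

Let $\MD$ be the moduli space of irreducible holomorphic connections of rank $r$
on $X$ whose determinant is the trivial connection. Let $\RD$ be the moduli
space of such connections with a frame at one point. We use the following
results of Simpson \cite{simpson}. Both spaces are quasi-projective, $\RD$
carries a universal family, $\RD\to\MD$ is a principal $PGL_r$-bundle, and
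monodromy gives biholomorphic maps $\RD\to\RB$ and
\[
\mon\colon\MD\to\MB .
\]
The pullback of Goldman's form is the usual symplectic form of $\MD$.

Let $N$ be a smooth irreducible variety. An {\it algebraic differential
equation} for maps $u$ from open subsets of $N$ to $\MB$ is an equation
$P(u)=0$, where $P$ is a polynomial with coefficients in $\C(N)$ in finitely
many expressions
\[
\xi_1\cdots\xi_j(f\circ u),\qquad j\ge0 .
\]
Here $f$ is a trace polynomial and the $\xi_i$ are rational vector fields on
$N$. Our main result is the following.

\begin{theorem} \label{T:main}
Let $X$ be any compact Riemann surface of genus $g\ge2$, and let $r\ge2$. If
$\mon\colon\MD\to\MB$ satisfies an algebraic differential equation, then so does
$F\circ\mon$ for every holomorphic symplectomorphism $F$ between open subsets
of $\MB$. Equivalently, the equation is satisfied by every holomorphic
symplectic map from an open subset of $\MD$ to $\MB$.
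\end{theorem}

We next recall the twist flows. Let $\gamma$ be an oriented nonseparating simple
closed curve and put $\pi'=\pi_1(X\setminus\gamma)$. The group $\pi$ is obtained
from $\pi'$ by adjoining a loop $\delta$ which crosses $\gamma$ once, subject to
a single relation
\begin{equation} \label{hnn}
\delta\alpha\delta^{-1}=\alpha'.
\end{equation}
Here $\alpha,\alpha'\in\pi'$ run along the two sides of $\gamma$.

Let $M^\gamma\subset\MB$ be the Zariski open set on which $\rho|_{\pi'}$ is
irreducible and $\rho(\alpha)$ has distinct eigenvalues. Let
$\varpi\colon\widetilde M^\gamma\to M^\gamma$ be the finite \'etale cover on
which these eigenvalues are labelled $\lambda_1,\dots,\lambda_r$, and let
$E_1,\dots,E_r$ be the spectral projections. For $z=\diag(z_i)\in T$ define an
algebraic automorphism $\Phi_z$ of $\widetilde M^\gamma$ by keeping
$\rho|_{\pi'}$ fixed and making the replacement
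\begin{equation} \label{twist}
\rho(\delta)\longmapsto\rho(\delta)\sum_i z_iE_i .
\end{equation}
We call the functions $\log(\lambda_i/\lambda_j)$, $i\ne j$, the {\it root
lengths} of $\gamma$. By Goldman's theorem \cite{gold2}, up to a constant factor
in the time variable, the Hamiltonian flow of $\log(\lambda_i/\lambda_j)$ is
$\Phi_z$ with $z_i=e^s$, $z_j=e^{-s}$ and all other entries equal to $1$.

A {\it handle pair} is a pair $(\alpha,\delta)$ in $\pi$ represented by simple
loops which meet only at the base point and cross there. Every nonseparating
simple closed curve belongs to such a pair. If $(\alpha,\delta)$ is a handle
pair, so is its image $(\alpha,\delta\alpha^n)$ under a power of a Dehn twist.

\begin{lemma} \label{L:generic}
Let $(\alpha,\delta)$ be a handle pair.

{\rm (i)} The map $\RB\to G\times G$, $\rho\mapsto(\rho(\alpha),\rho(\delta))$,
is dominant.

{\rm (ii)} Analytic continuation in $\RB$ realizes every permutation of the
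eigenvalues of $\rho(\alpha)$.
\end{lemma}

\begin{proof}
Complete the pair to a standard system of generators, with relation
$[\alpha,\delta][\alpha_2,\delta_2]\cdots=1$. An irreducible pair $(A,C)$ in
$G\times G$ gives the point $(A,C,C,A,I,\dots,I)$ of $\RB$. This proves (i). The
variety of irreducible pairs $(A,C)$ in which $A$ has distinct labelled
eigenvalues is irreducible, hence connected. This proves (ii).
\end{proof}

The same representations show that $M^\gamma$ is nonempty.

\section{Growth of parallel transport along a Strebel line} \label{S:growth}

Fix a nonseparating simple closed curve $\gamma$. By the theorem of Jenkins and
Strebel (see \cite{jenkins} and \cite[\S21]{strebel}) there is a holomorphic
quadratic differential $\psi$ on $X$ with the following property. Its zeros and
critical horizontal trajectories form a finite graph $\Gamma$, and
$X\setminus\Gamma$ is a single cylinder swept out by closed horizontal
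trajectories homotopic to $\gamma$. We take $\gamma$ to be the middle
trajectory. Then $X\setminus\gamma$ deformation retracts onto $\Gamma$, so
$\Gamma$ is connected. Let $X^\circ$ be the affine curve obtained by removing
the zeros of $\psi$.

Choose a vertical segment $\delta'$ across the cylinder with endpoints
$p_0,p_1\in\Gamma\cap X^\circ$, and a path $\delta''$ in $\Gamma$ from $p_1$ to
$p_0$. We use $p_0$ as base point. In \eqref{hnn} we take
$\delta=\delta''\delta'$, and we let $\alpha$ be the boundary circle of the
cylinder from which $\delta'$ starts.

The Fuchsian uniformization of $X$ gives a second order equation for sections of
$\Delta^{-1}$. In a local coordinate $w$ it has the form $y''+V(w)y=0$. Add
$t^2\psi$ to the potential, where $t\in\C$. In a coordinate with $\psi=dw^2$ the
equation becomes
\begin{equation} \label{schrodinger}
y''+\bigl(t^2+V(w)\bigr)y=0 .
\end{equation}
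This defines a connection on the bundle of $1$-jets of sections of
$\Delta^{-1}$. Let $(\mathcal E_0,\nabla_t)$ be its $(r-1)$st symmetric power.
The connection $\nabla_0$ is irreducible, because a cocompact Fuchsian group is
Zariski dense in $SL_2(\C)$. Hence $\nabla_t$ is irreducible for all but
finitely many $t$.

After a choice of frame at one point, the pairs $(\nabla_t,t)$ form a closed
curve in $\RD\times\C$. Let $S$ be an affine Zariski open subset of
$\RD\times\C$ which meets this curve and has \'etale coordinates, with
coordinate vector fields $\partial_\nu$. Let $\Lambda$ be the part of the curve
lying in $S$. We identify $\Lambda$ with the $t$-line minus a finite set.

The bundle $\mathcal E_0$ has trivial determinant, so it has an algebraic frame
over $X^\circ$. Regard this as a frame, independent of $t$, for the universal
bundle over $X^\circ\times\Lambda$. Since $X^\circ\times S$ is affine, it
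extends to a frame over a Zariski neighborhood of $X^\circ\times\Lambda$. Write
the universal connection in this frame as $d-a$. For every multi-index $I$,
\begin{equation} \label{coefficients}
\partial^Ia\,|_{X^\circ\times\Lambda}=\sum_j f_j(t)\,\omega_j ,
\end{equation}
a finite sum with $f_j$ rational and $\omega_j$ a holomorphic matrix
differential on $X^\circ$.

Let $\mathcal H$ be the ring of meromorphic functions on $S$ which are
holomorphic near $\Lambda$. For a path $c$ in $X$ with endpoints in $X^\circ$,
let $P_c$ be the matrix of parallel transport along $c$ in our frame. It has
entries in $\mathcal H$ and depends only on the homotopy class of $c$ in $X$.

We say that $u\in\mathcal H$ has {\it growth at most} $h$ if, for every $I$, the
restriction of $\partial^Iu$ to $\Lambda$
\begin{enumerate}
\item[(a)] is the product of a rational function and an entire function of
exponential type, and
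\item[(b)] is $O(e^{(h+\varepsilon)|t|})$ for every $\varepsilon>0$, as
$t\to\pm\infty$ through real values.
\end{enumerate}
Growth bounds add under multiplication. We call $u$ {\it tame} if it has growth
at most $0$. The tame functions form a ring which is stable under the
$\partial_\nu$ and contains the regular functions on $S$. Let $\mathcal K$ be
its field of fractions. We put
\[
A=P_\alpha,\qquad C=P_\delta,\qquad A'=P_{\alpha'}=CAC^{-1}.
\]
The result of this section is the following.

\begin{theorem} \label{T:growth}
{\rm (i)} The entries of $P_\sigma$ are tame for every $\sigma\in\pi'$.

{\rm (ii)} The functions $\tr(A^kC^{-1}\partial_\nu C)$, $k\ge0$, are tame.

{\rm (iii)} Some entry of $C$ is transcendental over $\mathcal K$.
\end{theorem}

We first need an estimate for a single path.

\begin{lemma} \label{L:transport}
If $c$ is a piecewise smooth path in $X^\circ$, the entries of $P_c$ have growth
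at most $(r-1)\int_c|\Imag\sqrt\psi|$. Moreover, there is $\kappa>0$ such that
$\|P_{\delta'}(t)\|\ge e^{\kappa|t|}$ on $\Lambda$ for all real $t$ with $|t|$
sufficiently large.
\end{lemma}

\begin{proof}
Continue a coordinate $w$ with $\psi=dw^2$ along $c$. For $|t|\ge1$ the vector
$Y=(y'+ity,\ y'-ity)^T$ converts \eqref{schrodinger} into
\begin{equation} \label{system}
\frac{dY}{dw}=\bigl[\diag(it,-it)+O(|t|^{-1})\bigr]Y,
\end{equation}
uniformly on $c$. The change from $(y,y')$ to $Y$ and its inverse are
polynomially bounded in $t$. The change to our algebraic frame does not depend
on $t$. By Gronwall's inequality, for every subarc $c'$ of $c$ and all complex
$t$ with $|t|\ge1$,
\begin{equation} \label{gronwall}
\|P_{c'}(t)\|\le \mathrm{const}\cdot|t|^{r-1}
\exp\Bigl((r-1)\int_{c'}|\Imag(t\sqrt\psi)|\Bigr),
\end{equation}
with a constant depending only on $c$. Also, $P_{c'}(t)$ is entire in $t$.

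Now apply the formula for variation of parameters repeatedly. It expresses
$\partial^IP_c$ as a finite sum of iterated integrals of products
\[
P_{c_j}\,(\partial^{I_j}a)\,P_{c_{j-1}}\cdots(\partial^{I_1}a)\,P_{c_0},
\]
taken over the subdivisions $c=c_j\cdots c_0$. The first assertion follows from
\eqref{coefficients} and \eqref{gronwall}.

On $\delta'$ we may write $w=w_0+is$, $0\le s\le h$, where $h$ is the height of
the cylinder. For real $t$, variation of parameters shows that the transport
matrix of \eqref{system} is
\[
\diag(e^{-ht},e^{ht})+O(|t|^{-1}e^{h|t|}).
\]
The second assertion follows, with any $\kappa<(r-1)h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:growth}]
A path in $\Gamma$ with endpoints in $X^\circ$ can be pushed off the zeros of
$\psi$ along small arcs. This makes $\int|\Imag\sqrt\psi|$ as small as we wish
and does not change the transport matrix. By Lemma \ref{L:transport} that matrix
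is tame. This proves (i), and shows that $P_{\delta''}^{\pm1}$ is tame.

For (ii), fix $\varepsilon>0$. Cut $\delta'$ into short segments and attach
$\delta''$ to the last one. This gives $C=C_n\cdots C_1$, where each
$C_j^{\pm1}$ has growth at most $\varepsilon$. Put
\[
A_j=(C_{j-1}\cdots C_1)\,A\,(C_{j-1}\cdots C_1)^{-1}.
\]
Then $A_1=A$, and for $j>1$ the matrix $A_j$ is the transport around a closed
horizontal trajectory. Hence every $A_j$ is tame. The Leibniz rule gives
\[
\tr(A^kC^{-1}\partial_\nu C)=\sum_{j=1}^n\tr(A_j^kC_j^{-1}\partial_\nu C_j).
\]
The left side thus has growth at most $2\varepsilon$ for every $\varepsilon$,
which proves (ii).

For (iii), suppose that an entry $f$ of $C$ satisfies $\sum_ju_jf^j=0$, with the
$u_j$ tame and not all zero. Since $S$ is connected, some derivative of some
$u_j$ does not vanish identically on $\Lambda$. Choose such a derivative
$\partial^I$ of least order. Applying it to the relation, we obtain a nontrivial
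relation
\[
\sum_j(\partial^Iu_j)\,f^j=0\quad\text{on }\Lambda .
\]
Let $v_f(t)$ be its highest nonzero coefficient. The elementary bound for the
roots of a polynomial gives $|v_ff|\le\sum_j|\partial^Iu_j|$. Thus
$v_ff=O(e^{\varepsilon|t|})$ on the real axis for every $\varepsilon>0$.

Suppose that every entry is algebraic over $\mathcal K$, and let $v$ be the
product of the $v_f$. Then $v\not\equiv0$ and
$|v|\,\|C\|=O(e^{\varepsilon|t|})$ for every $\varepsilon>0$. Since
$P_{\delta'}=P_{\delta''}^{-1}C$, Lemma \ref{L:transport} gives
$v=O(e^{-\kappa|t|/2})$. Removing a rational factor from $v$, we obtain a
nonzero entire function of exponential type which decays exponentially on the
real axis. Its Fourier transform is real analytic because of the decay, and has
compact support by the Paley--Wiener theorem. This is a contradiction.
\end{proof}

\section{Invariance of the equations under twisting} \label{S:twist}

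We now convert the estimates into an exact symmetry.

\begin{theorem} \label{T:twist}
Let $\gamma$ be a nonseparating simple closed curve. Let $U\subset\MD$ be a
connected open set on which $\mon$ lifts to a holomorphic map
$\widetilde u\colon U\to\widetilde M^\gamma$. For every $z\in T$, the map
$\varpi\circ\Phi_z\circ\widetilde u$ satisfies every algebraic differential
equation satisfied by $\mon$.
\end{theorem}

We keep the notation of Section \ref{S:growth}. The map $S\to\MD$ is smooth and
dominant. Choose a ball in $S$ lying over $U$ on which $A$ and $C$ are
holomorphic. The lift $\widetilde u$ labels the eigenvalues of $A$ on this ball,
and
\[
\mathcal K_1=\mathcal K(\lambda_1,\dots,\lambda_r)
\]
is a field of meromorphic functions there. It is algebraic over $\mathcal K$ and
stable under the $\partial_\nu$. The spectral projections $E_i$ of $A$ and
$E_i'$ of $A'$ have entries in $\mathcal K_1$.

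Let $C_0$ be the value of $C$ at the center of the ball, and put
$W=\sum_iE_i'C_0E_i$. This matrix has entries in $\mathcal K_1$. It equals $C_0$
at the center, so it is invertible over $\mathcal K_1$. Both $W$ and $C$
conjugate $A$ to $A'$. Therefore
\begin{equation} \label{tau}
C=W\sum_i\tau_iE_i
\end{equation}
for certain nonzero meromorphic functions $\tau_i$, and
$\tau_1\cdots\tau_r=1/\det W\in\mathcal K_1$. For $\mu\in\Z^r$ write
$\tau^\mu=\prod\tau_i^{\mu_i}$, and put $\mathbf 1=(1,\dots,1)$.

\begin{lemma} \label{L:independence}
Each $\partial_\nu\tau_i/\tau_i$ lies in $\mathcal K_1$. Monomials $\tau^\mu$
whose exponents are distinct modulo $\Z\mathbf 1$ are linearly independent over
$\mathcal K_1$.
\end{lemma}

\begin{proof}
Differentiating $E_j^2=E_j$ shows that $\tr(E_i\partial_\nu E_j)=0$ for all
$i,j$. Hence \eqref{tau} gives
\[
\frac{\partial_\nu\tau_i}{\tau_i}
=\tr(E_iC^{-1}\partial_\nu C)-\tr(E_iW^{-1}\partial_\nu W).
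\]
Since $E_i$ is a polynomial in $A$ over $\mathcal K_1$, the first assertion
follows from Theorem \ref{T:growth}(ii).

Suppose that there is a linear relation $\sum c_\mu\tau^\mu=0$ of the kind
excluded, and take one with the fewest terms. The logarithmic derivatives of the
terms lie in $\mathcal K_1$. They must be the same for all terms, for otherwise
differentiation would produce a shorter relation. The quotient of two terms is
therefore constant. Consequently the group
\[
\mathcal M=\{\mu\in\Z^r\colon\tau^\mu\in\mathcal K_1\}
\]
contains $\Z\mathbf 1$ properly.

By Lemma \ref{L:generic}(ii), every permutation of the $\lambda_i$ is realized
by analytic continuation along a loop in $S$. The loop may be taken to avoid any
given proper analytic subset. This continuation fixes $C$ and the elements of
$\mathcal K$. It permutes the $E_i$ and the $E_i'$ in the same way, so it fixes
$W$ and permutes the $\tau_i$. Thus $\mathcal M$ is stable under all
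permutations, and hence has finite index in $\Z^r$. It follows that the
$\tau_i$, and with them all entries of $C$, are algebraic over $\mathcal K$.
This contradicts Theorem \ref{T:growth}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:twist}]
Let $P(\mon)=0$. Pull the coefficients of $P$ back to $S$, and lift its vector
fields to rational vector fields on $S$. All the rational functions which then
occur lie in $\mathcal K$.

By \eqref{twist} and \eqref{tau}, the twist $\Phi_z$ replaces $\tau_i$ by
$z_i\tau_i$ and leaves the matrices $P_\sigma$, $\sigma\in\pi'$, unchanged. By
Theorem \ref{T:growth}(i), a trace polynomial of the twisted representation is
therefore a finite sum
\begin{equation} \label{weights}
\sum_\mu c_\mu\,\tau^\mu z^\mu ,
\end{equation}
where the $c_\mu\in\mathcal K_1$ do not depend on $z$. Such sums form a ring,
and by Lemma \ref{L:independence} this ring is closed under differentiation.
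Hence the pullback of $P(\varpi\circ\Phi_z\circ\widetilde u)$ has the form
\eqref{weights}. Since $z^{\mathbf 1}=1$ and $\tau^{\mathbf 1}\in\mathcal K_1$,
we may assume that the exponents are distinct modulo $\Z\mathbf 1$. The sum
vanishes at $z=I$, so all $c_\mu$ vanish by Lemma \ref{L:independence}. Thus it
vanishes for every $z$.
\end{proof}

It is convenient to restate this in terms of jets. Fix an affine Zariski open
set $N\subset\MD$ with \'etale coordinates. Let $J^k$ be the variety of $k$-jets
of maps from $N$ to $\MB$, and let $Z_k\subset J^k$ be the Zariski closure of
the set of $k$-jets of $\mon$. The source point and the derivatives of finitely
many trace polynomials embed $J^k$ as a locally closed subvariety of an affine
space. Thus $Z_k$ is cut out by equations satisfied by $\mon$. Conversely, each
such equation of order at most $k$ vanishes on $Z_k$ once its denominators are
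cleared.

\begin{corollary} \label{C:jets}
Over $M^\gamma$, the variety $Z_k$ is invariant under composition with the local
Hamiltonian flows of the root lengths of $\gamma$.
\end{corollary}

\begin{proof}
The cover $\varpi$ induces a finite \'etale map of jet varieties, which we also
denote by $\varpi$. This map is open, so the lifts of the jets of $\mon$ are
Zariski dense in $\varpi^{-1}(Z_k)$. By Theorem \ref{T:twist}, the algebraic map
$\varpi\circ\Phi_z$ sends these lifts into $Z_k$. Hence it sends all of
$\varpi^{-1}(Z_k)$ into $Z_k$.
\end{proof}

\section{The Lie algebra of twist flows and the proof of the main theorem}
\label{S:lie}

We now work on $\MB$ alone. Let $\F$ be an algebraic closure of $\C(\MB)$, let
$y_1,\dots,y_d$ be a transcendence basis of $\C(\MB)$, and write
$\partial_i=\partial/\partial y_i$. Let $\Omega$ be the $d$-dimensional
$\F$-vector space of $1$-forms with coefficients in $\F$. The Poisson structure
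gives an alternating form on $\Omega$,
\[
\langle\eta,\xi\rangle=\sum_{i,j}\Pi^{ij}\eta_i\xi_j,\qquad
\{f,f'\}=\langle df,df'\rangle .
\]
Let $\mathcal L$ be the Lie algebra over $\C$ generated, under the Poisson
bracket, by the root lengths of all nonseparating simple closed curves. Its
elements are taken modulo constants, and their derivatives of positive order lie
in $\F$.

\begin{theorem} \label{T:lie}
For every $k\ge1$, the vectors $(\partial^If)_{1\le|I|\le k}$, $f\in\mathcal L$,
span the space of all vectors $(v_I)_{1\le|I|\le k}$ over $\F$.
\end{theorem}

Let $\mathcal I$ be the $\F$-vector space of differential operators
$D=\sum_{|I|\ge1}a_I\partial^I$, $a_I\in\F$, which annihilate $\mathcal L$. The
theorem says that $\mathcal I=0$. Let $\Xi\subset\Omega$ be the common zero set
of the principal symbols of the operators in $\mathcal I$. It is a Zariski
closed cone, and it suffices to show that $\Xi=\Omega$. This will follow from
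three lemmas.

\begin{lemma} \label{L:characteristic}
If $\ell$ is a root length of a nonseparating simple closed curve, then
$d\ell\in\Xi$.
\end{lemma}

\begin{proof}
Let $(\alpha,\delta)$ be a handle pair with $\ell=\log(\lambda_2/\lambda_1)$ a
root length of $\alpha$. Let $D\in\mathcal I$ have order $k$ and principal
symbol $\sigma$. We work on a small ball in $\MB$ on which the $\lambda_i$ and
the coefficients of $D$ are realized as holomorphic functions. There we write
$\rho(\alpha)=A=\diag(\lambda_i)$ and $\rho(\delta)=C=[c_{ij}]$.

The operator $D$ annihilates the root lengths of $\delta\alpha^n$ and their
iterated brackets with the root lengths of $\alpha$. By Taylor's formula along
the twist flows, it annihilates $\log(\mu/\mu')$ for any two eigenvalues
$\mu,\mu'$ of $CzA^n$, provided that the constant diagonal matrix $z$ is near
$I$. (A scalar factor in $z$ has no effect.) By analytic continuation in $z$,
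the same holds for every diagonal matrix $z$, invertible or not, wherever $\mu$
and $\mu'$ are simple and nonzero.

Take $z=\diag(1,\zeta,0,\dots,0)$. Up to a common factor, the two relevant
eigenvalues are those of
\[
\begin{bmatrix}c_{11}&sc_{12}\\ c_{21}&sc_{22}\end{bmatrix},
\qquad s=\zeta e^{n\ell}.
\]
Put $c=c_{11}c_{22}-c_{12}c_{21}$. We find that $D$ annihilates
\[
\operatorname{arcsinh}\sqrt u,\qquad\text{where}\quad
u=\frac{(c_{11}+sc_{22})^2-4sc}{4sc}.
\]
The numerator of $u$ is a quadratic polynomial in $s$ with discriminant
$-16c\,c_{12}c_{21}$. By Lemma \ref{L:generic}(i), after shrinking the ball we
may assume that $c$ and $d\ell$ vanish nowhere, and that this polynomial has a
simple root $s_0$ which is holomorphic and nowhere zero.

Given a point $m$ of the ball and an integer $n$, choose $\zeta$ so that $s=s_0$
at $m$. Then $u(m)=0$, and $du(m)$ is a nonzero multiple of
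$n\,d\ell-d\log s_0$. For large $n$ this covector is nonzero. Near $m$ we have
\[
0=D\operatorname{arcsinh}\sqrt u
=\tfrac12\bigl(\tfrac12-1\bigr)\cdots\bigl(\tfrac12-k+1\bigr)\,
\sigma(du)\,u^{1/2-k}+O(|u|^{3/2-k}).
\]
Hence $\sigma(n\,d\ell-d\log s_0)=0$ at $m$. Dividing by $n^k$ and letting
$n\to\infty$ gives $\sigma(d\ell)=0$ at $m$, and $m$ was arbitrary.
\end{proof}

\begin{lemma} \label{L:transvection}
If $\xi,\eta\in\Xi$ and $c\in\F$, then $\xi+c\langle\eta,\xi\rangle\eta\in\Xi$.
\end{lemma}

\begin{proof}
Let $\mathcal S_k$ be the $\F$-vector space of $k$th order symbols of the
operators in $\mathcal I$ of order at most $k$. For $f\in\mathcal L$ let
$v=\{f,\cdot\}$, so that $v^j=\sum_l\Pi^{lj}\partial_lf$. Since $\mathcal L$ is a
Lie algebra, $[v,D]\in\mathcal I$ whenever $D\in\mathcal I$. Therefore
$\mathcal S_k$ is stable under
\begin{equation} \label{lift}
\sigma\longmapsto\sum_jv^j\,\partial_j\sigma
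-\sum_{i,j}(\partial_iv^j)\,\xi_j\,\frac{\partial\sigma}{\partial\xi_i}.
\end{equation}
This operator depends $\F$-linearly on the vector
$(\partial_if,\ \partial_i\partial_jf)$.

The vector $(0,\ \eta_i\eta_j)$ lies in the $\F$-span of these vectors. Indeed,
a linear form vanishing on the span is an element of $\mathcal I$ of order at
most two, and its second order symbol vanishes at $\eta$. Taking the
corresponding combination of the operators \eqref{lift}, we see that
$\mathcal S_k$ is stable under
\[
\langle\eta,\xi\rangle\sum_i\eta_i\frac{\partial}{\partial\xi_i}.
\]
This is an $\F$-linear nilpotent operator. The exponential of $c$ times it is
the substitution $\xi\mapsto\xi+c\langle\eta,\xi\rangle\eta$, and the lemma
follows.
\end{proof}

For the third lemma we fix some curves. Present the complement of a disk in $X$
as a disk with $2g$ bands, and let $a_1,b_1,\dots,a_g,b_g$ be the loops through
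the bands. If a loop $a$ leaves the disk at $a^+$ and returns at $a^-$, we
require the cyclic order
\[
a_1^+,\ b_1^+,\ a_1^-,\ b_1^-,\ \dots,\ a_g^+,\ b_g^+,\ a_g^-,\ b_g^- .
\]
Let $c$ be $a_j$ or $b_j$, with $j\ge2$. The loop $a_1c$ crosses the disk along
the two disjoint chords $a_1^-c^+$ and $c^-a_1^+$. It is therefore simple, and
it meets $b_1$ once. Likewise $a_1a_j$ meets $b_j$ once. We use the handle pairs
\begin{equation} \label{pairs}
(b_i,a_i)\quad(1\le i\le g),\qquad
(b_1,a_1a_j),\ (b_1,a_1b_j)\quad(2\le j\le g).
\end{equation}
Let $\mathcal C$ consist of the curves $\alpha$ and $\delta\alpha^n$,
$0\le n<2^r$, for all pairs $(\alpha,\delta)$ in \eqref{pairs}. Any two curves
in $\mathcal C$ are joined by a chain in $\mathcal C$ in which consecutive
curves meet once.

\begin{lemma} \label{L:span}
The differentials of the root lengths of the curves in $\mathcal C$ span
$\Omega$.
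\end{lemma}

\begin{proof}
Consider a first order deformation of a general $\rho\in\RB$ under which the
eigenvalues of all curves in $\mathcal C$ are stationary. It is given by a
cocycle $u\colon\pi\to\mathfrak{sl}_r$, where $\pi$ acts through
$\operatorname{Ad}\rho$. We must show that $u$ is a coboundary.

First we show this on the subgroup generated by a pair $(\alpha,\delta)$ from
\eqref{pairs}. After conjugation, $A=\rho(\alpha)$ is diagonal and stationary.
Put $C=\rho(\delta)=[c_{ij}]$. The quantities
\[
\tr\textstyle\bigwedge^j(CA^n)=\displaystyle\sum_{|I|=j}
\Bigl(\prod_{i\in I}\lambda_i\Bigr)^n\det C_{II},\qquad 0\le n<2^r,
\]
are stationary. For fixed $j$ the products $\prod_{i\in I}\lambda_i$ are
distinct, so all principal minors $\det C_{II}$ are stationary. Hence so are
$c_{ii}$, $c_{ij}c_{ji}$ and $c_{ij}c_{jk}c_{ki}+c_{ik}c_{kj}c_{ji}$. With
$x_{ij}=\dot c_{ij}/c_{ij}$ this gives $x_{ij}+x_{ji}=0$ and, for distinct
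$i,j,k$,
\[
(x_{ij}+x_{jk}+x_{ki})(c_{ij}c_{jk}c_{ki}-c_{ik}c_{kj}c_{ji})=0 .
\]
The second factor is nonzero by Lemma \ref{L:generic}(i). Thus $x_{ij}=x_i-x_j$
for suitable $x_i$. The deformation of $(A,C)$ is then an infinitesimal diagonal
conjugation, as claimed.

Subtracting a coboundary, we may assume that $u(a_1)=u(b_1)=0$. Fix $j\ge2$.
There is $x\in\mathfrak{sl}_r$ with $u(c)=cx-x$ for $c=a_j$ and $c=b_j$. For
either choice of $c$, the pair $(b_1,a_1c)$ supplies $y\in\mathfrak{sl}_r$ with
$b_1y=y$ and
\[
a_1cy-y=u(a_1c)=a_1(cx-x).
\]
Equivalently,
\begin{equation} \label{gluing}
y-a_1^{-1}y=c(x-y)-(x-y).
\end{equation}
Write $\mathfrak t_\sigma$ for the fixed space of $\sigma\in\pi$ in
$\mathfrak{sl}_r$. The right side of \eqref{gluing} is orthogonal to
$\mathfrak t_c$ under the trace form. Thus $y$ is in the kernel of the pairing
\[
\mathfrak t_{b_1}\times\mathfrak t_c\to\C,\qquad
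(y,y')\mapsto\tr\bigl((y-a_1^{-1}y)\,y'\bigr).
\]

We claim that this pairing is nondegenerate for general $\rho$. Since $\RB$ is
irreducible, it suffices to give one example in which $\rho(b_1)$ and $\rho(c)$
have distinct eigenvalues. Let $D_0$ be the diagonal matrix of consecutive
powers of $e^{2\pi i/r}$ and $D_1$ the cyclic shift, both rescaled to lie in
$G$. They generate an irreducible group and commute up to a scalar. Send $b_1$
and $c$ to $D_0$, and $a_1$ to $D_1$. Send the other generator of the $j$th
handle to $D_1^{\pm1}$, with the sign for which the two commutators cancel. Send
the remaining generators to $I$. Both fixed spaces then consist of the diagonal
matrices of trace zero, and the cyclic shift fixes no nonzero such matrix. The
claim follows.

Hence $y=0$, and \eqref{gluing} gives $cx=x$. As this holds for both $c=a_j$ and
$c=b_j$, we get $u(a_j)=u(b_j)=0$. Thus $u=0$.
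\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lie}]
Let $(\alpha,\delta)$ be a handle pair, and let $E_i$ and $F_i$ be the spectral
projections of $\rho(\alpha)$ and $\rho(\delta)$. By \eqref{twist}, the bracket
of a root length of $\alpha$ with a root length of $\delta$ is a nonzero
constant times
\[
\tr\bigl((E_i-E_j)(F_k-F_l)\bigr).
\]
This is a function on the irreducible variety of pairs of matrices with distinct
labelled eigenvalues, and it equals $2$ at a suitable commuting pair. By Lemma
\ref{L:generic}(i) it is a nonzero element of $\F$.

Because of the chains in $\mathcal C$, we can therefore list the differentials
in Lemma \ref{L:span} as $\eta_1,\eta_2,\dots$ in such a way that each one after
the first has nonzero pairing with an earlier one. They all lie in $\Xi$ by
Lemma \ref{L:characteristic}. Let $\Omega_j$ be the span of
$\eta_1,\dots,\eta_j$, so that $\Omega_1\subset\Xi$.

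Suppose that $\Omega_j\subset\Xi$. By Lemma \ref{L:transvection}, $\Xi$ contains
$\xi+\F\eta_{j+1}$ for every $\xi\in\Omega_j$ with
$\langle\eta_{j+1},\xi\rangle\ne0$. These vectors are Zariski dense in
$\Omega_{j+1}$, so $\Omega_{j+1}\subset\Xi$. By induction and Lemma
\ref{L:span}, $\Xi=\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix $k\ge1$. By Theorem \ref{T:lie} there are finitely many nonseparating simple
closed curves $\gamma_i$ and a nonempty Zariski open set
$M'\subset\bigcap_iM^{\gamma_i}$ with the following property. At each point of
$M'$, the Hamiltonian vector fields of the root lengths of the $\gamma_i$,
together with their iterated brackets, span the $k$-jets of all Hamiltonian
vector fields.

Take $b\in N$ with $m=\mon(b)\in M'$. Let $\Sigma$ be the complex manifold of
$k$-jets at $m$ of local symplectomorphisms of $\MB$. It is a principal bundle
over $\MB$ whose structure group is an extension of $Sp_d(\C)$ by a unipotent
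group. Hence it is connected. Its tangent space at the identity consists of the
$k$-jets at $m$ of Hamiltonian vector fields. Put
\[
\Sigma'=\{F\in\Sigma\colon j^k_b(F\circ\mon)\in Z_k\}.
\]
This is a closed analytic subset containing the identity.

By Corollary \ref{C:jets}, the vector fields induced on $\Sigma$ by the root
lengths of the $\gamma_i$ preserve the ideal of $\Sigma'$ at the identity. So do
their brackets, and together these fields span the tangent space. The ideal is
therefore stable under all derivations. Since it is a proper ideal, it is zero.
Thus $\Sigma'$ has an interior point, and $\Sigma'=\Sigma$.

It follows that, for any local symplectomorphism $F$, the $k$-jet of
$F\circ\mon$ lies in $Z_k$ on a dense subset of its domain. Hence $F\circ\mon$
satisfies every equation of order at most $k$ which $\mon$ satisfies.
\end{proof}

The same proof applies to projective structures. Identify these with the space
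$Q(X)$ of holomorphic quadratic differentials, and let
$\operatorname{hol}\colon Q(X)\to\MB$ be the monodromy map, with $r=2$. It is a
Lagrangian immersion (see \cite{hejhal} and \cite{kawai}).

\begin{corollary} \label{C:projective}
For every $X$ of genus $g\ge2$, an algebraic differential equation satisfied by
$\operatorname{hol}$ is satisfied by every holomorphic Lagrangian immersion of
an open subset of $Q(X)$ into $\MB$.
\end{corollary}

\begin{proof}
The connections \eqref{schrodinger} belong to $Q(X)$. We may therefore replace
both $\RD$ and $\MD$ by $Q(X)$ in Sections \ref{S:growth} and \ref{S:twist}. The
permutations in Lemma \ref{L:independence} are no longer needed, since a
subgroup of $\Z^2$ properly containing $\Z\mathbf 1$ has finite index. By
\cite{dk} the image of $\operatorname{hol}$ is Zariski dense, so
$\operatorname{hol}^{-1}(M')$ is dense in $Q(X)$. The proof of Theorem
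\ref{T:main} now shows that the equation holds for every
$F\circ\operatorname{hol}$. By the Darboux--Weinstein theorem, every germ of a
Lagrangian immersion has this form.
\end{proof}

\section{The Cauchy kernel as a function of the factor of automorphy}
\label{S:kernel}

Fix distinct points $p,q\in X$ and frames of $\Delta$ at these points. If
$\chi\colon\pi\to G$ satisfies $h^0(\chi\otimes\Delta)=0$, then $K(\chi;p,q)$ is
a linear map from the fiber at $q$ to the fiber at $p$. Since $\det\chi$ is
trivial, $\det K(\chi;p,q)$ is a well defined number. As before,
$\partial_i=\partial/\partial y_i$ refers to a transcendence basis of
$\C(\MB)$. One may take the $y_i$ to be traces of suitable matrices
$\chi(\sigma)$.

\begin{theorem} \label{T:kernel}
Let $x$ be a nonconstant rational function on $\MD$, and put
$f=x\circ\mon^{-1}$. Then the functions $\partial^If$, $|I|\ge0$, are
algebraically independent over $\C(\MB)$. This holds in particular for
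\[
f(\chi)=\det K(\chi;p,q).
\]
\end{theorem}

\begin{proof}
Suppose that the $\partial^If$ satisfy a polynomial relation over $\C(\MB)$. For
a locally invertible map $u$ from $\MD$ to $\MB$, the chain rule expresses the
derivatives of $x\circ u^{-1}$ rationally in terms of the jet of $u$. After
clearing denominators, the relation thus becomes an algebraic differential
equation for $\mon$. By Theorem \ref{T:main}, the same relation holds for
$f\circ F$, where $F$ is any local symplectomorphism of $\MB$.

The values of $f$ at the points where it is holomorphic and $df\ne0$ form a
nonempty open set $O\subset\C$. By Darboux's theorem, every germ of a
holomorphic function with nonzero differential and with value in $O$ has the
form $f\circ F$. The relation therefore holds on a nonempty open set of jets,
and so it is trivial.

It remains to check that $\det K(\chi;p,q)$ is a nonconstant rational function
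on $\MD$. When $h^0(\chi\otimes\Delta)=0$, the residue map from
$H^0(\chi\otimes\Delta(q))$ to the fiber at $q$ is an isomorphism, by the
Riemann--Roch theorem. The kernel $K(\chi;p,q)$ is its inverse followed by
evaluation at $p$. Both maps are algebraic in the universal family over $\RD$,
so the determinant is rational.

To see that it is nonconstant we may use reducible representations, because the
determinant is continuous where defined and $\RB$ is dense in $\Hom(\pi,G)$. Let
$\chi$ be a sum of unitary characters corresponding to points $z_1,\dots,z_r$
with sum $0$. Put $v=\phi(q)-\phi(p)$, a nonzero point of the Jacobian. By
\eqref{scalar},
\[
\det K(\chi;p,q)=E(q,p)^{-r}\prod_{i=1}^r\frac{\theta(z_i+v)}{\theta(z_i)} .
\]
Fix general $z_3,\dots,z_r$ with sum $w\ne v$, where $w=0$ if $r=2$. As a
function of $z_1$ the product is a nonzero multiple of
\[
\frac{\theta(z_1+v)\,\theta(z_1+w-v)}{\theta(z_1)\,\theta(z_1+w)} .
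\]
The theta divisor is irreducible and differs from its nontrivial translates, so
this function has a pole along it.
\end{proof}

Finally we make precise the statement that no explicit formula exists. Call a
holomorphic function {\it admissible} if either
\begin{enumerate}
\item[(a)] it is a function of fewer than $d$ variables, or
\item[(b)] it and all of its partial derivatives generate a field of finite
transcendence degree over $\C$.
\end{enumerate}
Class (a) contains, for example, the gamma and zeta functions. Class (b)
contains the algebraic functions, the exponential and the logarithm, abelian
integrals, hypergeometric functions and the Painlev\'e transcendents.

Class (b) also contains the theta function of any genus, regarded as a function
of both $z$ and the period matrix. Indeed, the addition formula writes
$\theta(z+w)\theta(z-w)$ as a sum of products $\Theta_j(z)\Theta_j(w)$ of second
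order theta functions. Expand it at $w=0$, differentiate once more in $z$, and
use the heat equation. This expresses all derivatives of $\theta$ through
finitely many functions and the derivatives of theta constants. The latter
generate a field of finite transcendence degree \cite{bz}.

We say that a local holomorphic function on $\MB$ {\it has a finite formula} if
it is obtained from algebraic functions by finitely many of the following
operations:
\begin{enumerate}
\item[(i)] partial differentiation;
\item[(ii)] integration of a closed $1$-form whose coefficients have already
been obtained;
\item[(iii)] substitution into an admissible function (this includes the
arithmetic operations);
\item[(iv)] solution of a system of equations with nonzero Jacobian, the
equations being built by (iii) from the unknowns and from functions already
obtained.
\end{enumerate}

\begin{corollary} \label{C:noformula}
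Let $X$ be any compact Riemann surface of genus $g\ge2$, let $r\ge2$, and let
$p\ne q$. Then $\det K(\chi;p,q)$ does not have a finite formula on any nonempty
open subset of $\MB$.
\end{corollary}

\begin{proof}
We use a count of derivatives which goes back to Ostrowski \cite{ostrowski}. For
a function $f$ let $t_k(f)$ be the transcendence degree over $\C$ of the field
generated by the $\partial^If$ with $|I|\le k$. We claim that
$t_k(f)=O(k^{d-1})$ whenever $f$ has a finite formula.

The bound holds for algebraic functions, and it is clearly preserved by (i) and
(ii). The derivatives of order at most $k$ of an admissible function generate a
ring of transcendence degree $O(k^{d-1})$. Substitution of holomorphic functions
is a ring homomorphism, so it does not increase this degree. In (iii) and (iv),
the chain rule expresses the derivatives of order at most $k$ of the new
functions rationally in terms of
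the new functions themselves, finitely many such substituted rings, and the
derivatives of order at most $k$ of the old functions. This proves the claim.

On the other hand, Theorem \ref{T:kernel} gives $t_k(\det K)=\binom{k+d}{d}$.
\end{proof}

{\bf Remark:} Restricting to unitary bundles does not help. The irreducible
$SU(r)$ representations form a totally real submanifold of $\MB$ of real
dimension $d$. An identity between holomorphic functions on an open piece of it
therefore extends to an open subset of $\MB$. Nor can the matrix $K(\chi;p,q)$
have a formula in terms of the entries of the matrices $\chi(\sigma)$: we could
restrict it to a local algebraic section of $\RB\to\MB$ and take the
determinant.

The proof of Corollary \ref{C:noformula} applies to every function in Theorem
\ref{T:kernel}. These include the nonconstant rational functions on the moduli
space of semistable bundles with trivial determinant, that is, the nonconstant
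quotients of nonabelian theta functions of the same level.

\end{document}
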